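\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Semilinear Klein--Gordon systems]{Threshold for small-data global existence for semilinear Klein--Gordon systems in four and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the critical power for small-data global existence for Klein--Gordon systems $\Box u+u=F(u)$ in every space dimension $N\ge4$, where $F$ is of class $C^{1,p-1}$ and vanishes to order $p$. It is the positive root $p_*$ of $(N+2)p^2-(N+4)p-2=0$. For $p\le p_*$, including the endpoint, we construct a system whose solutions blow up for arbitrarily small multiples of fixed smooth compactly supported data. Since $p_*>1+2/N$, this confirms for systems the conjecture of Keel and Tao that $1+2/N$ is not the threshold in high dimensions. For $p_*<p<1+4/N$ we prove global existence for every such system, by a dispersive estimate between hyperboloids.
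\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the semilinear Klein--Gordon system
\begin{equation}\label{KG}\tag{NLKG}
\begin{cases}
\Box u+u=F(u), & (t,x)\in[0,\infty)\times\R^N,\\
u(0,x)=\varepsilon f(x),\quad \partial_tu(0,x)=\varepsilon g(x), & x\in\R^N.
\end{cases}
\end{equation}
Here $\Box=\partial_t^2-\Delta$, the unknown $u$ takes values in $\R^d$, the functions $f,g$ belong to $C_0^\infty(\R^N;\R^d)$, and $\varepsilon>0$ is small.

Free waves decay like $t^{-N/2}$. If $F$ is of order $p$, the energy inequality therefore suggests global existence for $p>1+2/N$. Lindblad and Sogge \cite{LS} proved this for $N\le3$. Keel and Tao \cite{KT} gave examples of blow-up for $p\le1+2/N$, and conjectured that $1+2/N$ is not the correct threshold in higher dimensions; see also the account in \cite[Section~1]{Sch}.

We have two aims. The first is to show that, for every $N\ge4$, blow-up occurs up to and including a Strauss-type exponent larger than $1+2/N$. The second is to prove global existence above the same exponent.

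We use the usual H\"older notion of a nonlinearity of order $p$.

\begin{assumption}
Let $1<p\le2$. We require that $F\in C^1(\R^d;\R^d)$ and
\begin{equation}\label{A}\tag{A}
F(0)=0,\qquad DF(0)=0,\qquad |DF(a)-DF(b)|\le C_F|a-b|^{p-1}\quad(a,b\in\R^d).
\end{equation}
\end{assumption}

\begin{defi}[Solution]\label{def:sol}
A solution on an interval $I$ is a function $u\in C(I;H^1)\cap C^1(I;L^2)$ that takes the prescribed data and satisfies the equation in the sense of distributions.
\end{defi}

All powers considered below are energy-subcritical. By the standard local theory (cf.\ \cite{GV}), there is a unique maximal solution, and its $H^1\times L^2$ norm is unbounded if its lifespan is finite.

\subsection{Main results}

Let $p_{\rm st}(N)$ be the Strauss exponent, the positive root of $Np^2-(N+2)p-2=0$. We set
\[
p_*:=p_{\rm st}(N+2)=\frac{N+4+\sqrt{N^2+16N+32}}{2(N+2)}.
\]
For $p>1$ we have
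\begin{equation}\label{balance}
p\le p_*\quad\Longleftrightarrow\quad N+1-\frac{Np}2-p\ \ge\ N-\frac2{p-1},
\end{equation}
with equality at $p=p_*$. The polynomial $(N+2)p^2-(N+4)p-2$ takes the value $-2(N^2-2N-4)/N^2$ at $p=1+2/N$. Thus $p_*<1+2/N$ for $N\le3$, whereas
\[
1+\frac2N<p_*<1+\frac4{N+2}\qquad\text{for }N\ge4.
\]

We begin with the negative result.

\begin{thm}[Blow-up up to and including the threshold]\label{thm:blow}
Let $N\ge4$, $1<p\le p_*$ and $d\ge6N+11$. There exist $F$ satisfying \eqref{A}, functions $f,g\in C_0^\infty(\R^N;\R^d)$ and a sequence $\varepsilon_k\downarrow0$ such that, for every $k$, \eqref{KG} with $\varepsilon=\varepsilon_k$ has no solution on $[0,\infty)$.
\end{thm}

\begin{rem}[Origin of the exponent]\label{rem:idea}
The starting point is an idea of Miyazaki and Sobajima \cite{MS} and of Grira, Miyazaki and Tayachi \cite{GMT} for Schr\"odinger equations with nonlinearity $|u|^p$. A test function at the parabolic scale $t\sim R^2$, $|x|\sim R$ bounds the integral of the nonlinear term by $R^{N-2/(p-1)}$. A free wave contributes $R^{N+1-Np/2}$ already on the much smaller region $t\sim|x|\sim R$. The two bounds conflict below $p_{\rm st}(N)$.

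For \eqref{KG}, the parabolic test function detects only sources that oscillate like $e^{it}$, while a free wave oscillates like $e^{i\sqrt{t^2-|x|^2}}$. We produce the factor $e^{it}$ with an autonomous nonlinearity by reading the time off the amplitude of the wave. This requires a relative precision $R^{-1}$, which under \eqref{A} costs a factor $R^{-p}$. The comparison then becomes \eqref{balance}. At $p=p_*$ the powers of $R$ agree, and we gain by adding the contributions of many scales.
\end{rem}

The next theorem shows that the range in Theorem \ref{thm:blow} cannot be enlarged.

\begin{thm}[Global existence above the threshold]\label{thm:global}
Let $N\ge4$, $d\ge1$ and $p_*<p<1+4/N$, and assume \eqref{A}. For all $f,g\in C_0^\infty(\R^N;\R^d)$ there is $\varepsilon_0>0$ such that \eqref{KG} has a unique solution on $[0,\infty)$ whenever $0<\varepsilon\le\varepsilon_0$.
\end{thm}

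\begin{cor}[The critical power]
Let $N\ge4$ and $1<p<1+4/N$. The conclusion of Theorem \ref{thm:global} holds for every system satisfying \eqref{A} if and only if $p>p_*$.
\end{cor}

\begin{rem}
The nonlinearity in Theorem \ref{thm:blow} is built for the purpose, and we have not tried to minimize $d$. Theorem \ref{thm:global} covers scalar equations. We do not decide whether a smaller exponent suffices for them, or for a particular nonlinearity such as a pure power.
\end{rem}

\subsection{Examples and comparison with previous works}

Condition \eqref{A} holds for $|u|^p$, for $\mu|u|^{p-1}u$ with $\mu\in\C$, and for every $F$ that is homogeneous of degree $p$ and smooth away from the origin. No sign condition, conservation law or symmetry of the data is needed in Theorem \ref{thm:global}.

We first recall the existence results. Strauss \cite{Str} treated powers above $p_{\rm st}(N)$, a number smaller than $1+4/N$. Klainerman \cite{Kl} and Shatah \cite{Sh} treated quadratic nonlinearities in three dimensions, and Lindblad and Sogge \cite{LS} reached $p>1+2/N$ for $N\le3$. For $N\ge4$, the widest range known to us is that of Hayashi and Naumkin \cite{HN}, who treated power nonlinearities with $1+4/(N+2)<p<1+4/N$. They allow data in weighted Sobolev spaces and also construct the scattering operator, which we do not discuss. Theorem \ref{thm:global} lowers their exponent in every dimension $N\ge4$. For $N=4$, for instance, it replaces $5/3$ by $(2+\sqrt7)/3\approx1.549$.

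Its proof uses hyperboloids and Lorentz boosts, following \cite{Kl,LS}; Tataru \cite{Tat} used dispersive estimates on hyperbolic space for the massless equation. Our linear estimate is an analogue of the $L^{r'}$--$L^r$ estimate of Marshall, Strauss and Wainger \cite{MSW}. The treatment of fractional regularity below $p$ by second differences follows Ginibre, Ozawa and Velo \cite{GOV}.

We now turn to blow-up. The examples of Keel and Tao \cite{KT} have $p\le1+2/N$ and allow $F$ to depend on first derivatives. The results of \cite{MS,GMT} exclude scattering states for Schr\"odinger equations strictly below the Strauss exponent; from them we take the comparison described in Remark \ref{rem:idea}. The test-function method goes back to \cite{MP,Zh}, and solutions of the adjoint linear equation serve as test functions in, for example, \cite{YZ}. The device of defining a nonlinearity by its values along a prescribed vector-valued function is borrowed from Tao \cite{Tao}, who used it for large solutions of supercritical wave systems.

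Section \ref{sec:pre} introduces the function spaces and the linear estimates. Theorem \ref{thm:global} is proved in Section \ref{sec:global}, and Theorem \ref{thm:blow} in Section \ref{sec:blow}. Appendix \ref{app} contains the proof of the dispersive estimate.

\section{Preliminaries}\label{sec:pre}

We write $\jb x=(1+|x|^2)^{1/2}$ and $\T=\R/2\pi\mathbb Z$, and $r'$ is the exponent conjugate to $r$. The forward fundamental solution of $\Box+1$ is denoted by $E$. Inside the forward light cone we put $\rho=\sqrt{t^2-|x|^2}$.

\subsection{Besov spaces on the hyperboloid}

We parametrize the unit hyperboloid $\HH^N$ by $(\jb\omega,\omega)$, $\omega\in\R^N$. Its invariant measure is $d\mu=d\omega/\jb\omega$, and $\|\cdot\|_r$ is the norm of $L^r(d\mu)$. The $j$-th boost with parameter $h$ replaces $\omega_j$ by $\omega_j\cosh h+\jb\omega\sinh h$ and fixes the other coordinates of $\omega$. Composition with it defines a group $\Lambda_j(h)$ of isometries of every $L^r$. For $0<s<2$ we set
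\[
\Delta_{j,h}=\Lambda_j(h)-2+\Lambda_j(-h),\qquad
\|v\|_{B^s_r}=\|v\|_r+\max_{1\le j\le N}\sup_{h>0}h^{-s}\|\Delta_{j,h}v\|_r .
\]

\begin{lem}[Sobolev embedding]\label{lem:sob}
If $1\le r\le m<\infty$ and $N(1/r-1/m)<s$, then $\|v\|_m\lesssim\|v\|_{B^s_r}$.
\end{lem}

\begin{proof}
Let $\|v\|_{B^s_r}=1$ and $0<h\le1$. Put $M_j=\frac12\int_{-1}^1\Lambda_j(hb_j)\,db_j$ and $M=M_1\cdots M_N$. Each $M_j$ is a contraction on $L^r$, and $\|v-M_jv\|_r\le h^s$. Hence $\|v-Mv\|_r\le Nh^s$.

The value $Mv(\omega)$ is the average over $b\in[-1,1]^N$ of $v$ at a point $\omega(b)$. The $j$-th coordinate of $\omega(b)$ depends only on $b_1,\dots,b_j$, and its $b_j$-derivative is at least $h$. So $b\mapsto\omega(b)$ is injective. Each of these derivatives is comparable to $h\jb{\omega(b)}$, which gives $db\lesssim h^{-N}d\mu$. Therefore $\|Mv\|_\infty\lesssim h^{-N/a}\|v\|_a$ for $a\ge1$.

Suppose that $\|v\|_a\lesssim1$ for some $a\ge r$. For large $\ell$, take $h=C\ell^{-a/N}$ so that $|Mv|\le\ell/2$. Then
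\[
\mu\{|v|>\ell\}\le\mu\{|v-Mv|>\ell/2\}\lesssim\ell^{-r-sra/N}.
\]
Hence $\|v\|_{\tilde a}\lesssim1$ for $r\le\tilde a<r+sra/N$. By hypothesis, $r+sra/N-a$ has a positive minimum on $r\le a\le m$. Starting from $a=r$, we reach $m$ in finitely many steps.
\end{proof}

\subsection{Linear estimates}

Let $q=2(N+1)/(N-1)$. For $G$ supported in $t\ge0$, the estimate of Strichartz \cite{Stz} reads
\begin{equation}\label{strich}
\|w\|_{L^q_{t,x}}+\|(w,\partial_tw)\|_{C_t(H^{1/2}\times H^{-1/2})}\lesssim\|G\|_{L^{q'}_{t,x}},\qquad w=E*G.
\end{equation}
Note that $1/q'-1/q=2/(N+1)$. Suppose that $w\in L^q$ and $w=E*(aw+G)$ on a slab $[0,T]\times\R^N$, where $a\in L^{(N+1)/2}$ is matrix-valued. Dividing $[0,T]$ into intervals on which the norm of $a$ is small, we obtain
\begin{equation}\label{pot}
\|w\|_{L^q}\le C\bigl(\|a\|_{L^{(N+1)/2}}\bigr)\|G\|_{L^{q'}}.
\end{equation}
By finite speed of propagation, the slab may be replaced by a backward light cone.

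Next we recall the stationary phase expansion of free waves; see \cite[Section~7.2]{Ho}. Our convention is $\widehat S(\xi_0,\xi)=\iint e^{-it\xi_0+ix\cdot\xi}S\,dx\,dt$, so that $\widehat{i\nabla S}=\xi\widehat S$.

\begin{prop}[Asymptotics of free waves]\label{prop:asym}
There are constants $c_\pm\ne0$ with the following property. If $S\in C_0^\infty(\R^{1+N})$, then for large $t$ and $|x|\le t/2$,
\[
E*S=t^{-N/2}\sum_\pm e^{\pm i\rho}a_\pm(\log t,x/t).
\]
The functions $a_\pm$ are smooth, and
\[
a_\pm(\tau,\nu)-c_\pm\jb\xi^{N/2}\widehat S(\pm\jb\xi,\pm\xi),\qquad \xi=\frac{\nu}{\sqrt{1-|\nu|^2}},
\]
tends to zero as $\tau\to\infty$ with all its derivatives, uniformly for $|\nu|\le1/2$.
\end{prop}

Finally we use the coordinates $(t,x)=\rho(\jb\omega,\omega)$, in which $dx\,dt=\rho^Nd\mu\,d\rho$. For $v=\rho^{N/2}u$,
\[
\rho^{N/2}(\Box+1)u=\partial_\rho^2v+(1+\rho^{-2}\mathcal B)v,\qquad \mathcal B=-\Delta_{\HH^N}-\frac{N(N-2)}4 .
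\]
Since $-\Delta_{\HH^N}\ge(N-1)^2/4$, the operator $\mathcal B$ is positive. For $b\ge0$, let $\phi(\rho,\sigma;b)$ solve
\begin{equation}\label{ode}
\partial_\rho^2\phi+(1+b\rho^{-2})\phi=0,\qquad \phi|_{\rho=\sigma}=0,\qquad\partial_\rho\phi|_{\rho=\sigma}=1 .
\end{equation}
The operator $\mathcal U(\rho,\sigma)=\phi(\rho,\sigma;\mathcal B)$ commutes with the boosts. Let $\mathcal C=\{t\ge|x|+1\}$, and note that $\rho\ge1$ on $\mathcal C$. If $G$ is supported in $\mathcal C$, then so is $E*G$, and
\begin{equation}\label{duh}
\rho^{N/2}(E*G)(\rho)=\int_1^\rho\mathcal U(\rho,\sigma)\,\sigma^{N/2}G(\sigma)\,d\sigma .
\end{equation}

\begin{prop}[Dispersive estimate between hyperboloids]\label{prop:disp}
Let $0<\theta<N/(N+2)$ and $1/r=1/2-\theta/N$. For every sufficiently small $\kappa>0$,
\[
\|\mathcal U(\rho,\sigma)v\|_r\le C(\rho\sigma)^\theta(\rho-\sigma)^{\kappa-\theta}\|v\|_{r'},\qquad 0<\sigma<\rho .
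\]
The same bound holds from $B^s_{r'}$ to $B^s_r$.
\end{prop}

The proof is postponed to Appendix \ref{app}. By this estimate and density, \eqref{duh} holds for sources that are locally bounded in $\rho$ with values in $L^{r'}$.

\section{Small-data global existence in the complementary range}\label{sec:global}

In this section $p_*<p<1+4/N$. We first choose the exponents. Put
\[
\theta_1=\frac{N(p-1)}2-1>0,\qquad\theta_2=\frac{N(p-1)}{2(p+1)}<\frac N{N+2}.
\]
For $0<\theta<\min(\theta_1,\theta_2)$, define $r$ and $m$ by
\begin{equation}\label{exps}
\frac1r=\frac12-\frac\theta N,\qquad\frac1{r'}=\frac1r+\frac{p-1}m .
\end{equation}
Then $r<p+1<m<\infty$, and
\[
N\Bigl(\frac1r-\frac1m\Bigr)=\frac N2-\frac{p+1}{p-1}\,\theta .
\]
The right-hand side vanishes at $\theta=\theta_2$. At $\theta=\theta_1$ it equals $\frac2{p-1}+1-\frac{Np}2$, which is less than $p$ by \eqref{balance}. Taking $\theta$ close to $\min(\theta_1,\theta_2)$, we can therefore fix $s$, and $\kappa>0$ as in Proposition \ref{prop:disp}, with
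\begin{equation}\label{choice}
N\Bigl(\frac1r-\frac1m\Bigr)<s<p,\qquad\theta+p\kappa<\theta_1 .
\end{equation}

\begin{lem}[Nonlinear estimates]\label{lem:nl}
Assume \eqref{A}. With constants that depend on $F$ only through $C_F$,
\[
\|F(v)\|_{B^s_{r'}}\lesssim\|v\|_{B^s_r}^p,\qquad
\|F(v)-F(w)\|_{r'}\lesssim\bigl(\|v\|_{B^s_r}+\|w\|_{B^s_r}\bigr)^{p-1}\|v-w\|_r .
\]
\end{lem}

\begin{proof}
The second estimate follows from H\"older's inequality, \eqref{exps} and Lemma \ref{lem:sob}. With $w=0$ it also bounds $\|F(v)\|_{r'}$. By Taylor's formula,
\[
|\Delta_{j,h}F(v)|\lesssim|v|^{p-1}|\Delta_{j,h}v|+\sum_\pm|(\Lambda_j(\pm h)-1)v|^p .
\]
The first term is $O(h^s\|v\|_{B^s_r}^p)$ in $L^{r'}$. For the second, interpolation between $L^r$ and $L^m$ gives
\[
\|\Delta_{j,h}v\|_{pr'}\le\|\Delta_{j,h}v\|_r^{1/p}(4\|v\|_m)^{1-1/p}\lesssim h^{s/p}\|v\|_{B^s_r}.
\]
We iterate the identity $\Lambda_j(h)-1=\frac12(\Lambda_j(2h)-1)-\frac12\Lambda_j(h)\Delta_{j,h}$. Since $s<p$, this yields
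\[
\|(\Lambda_j(\pm h)-1)v\|_{pr'}\le\sum_{l\ge0}2^{-l-1}\|\Delta_{j,2^lh}v\|_{pr'}\lesssim h^{s/p}\|v\|_{B^s_r}.\qedhere
\]
\end{proof}

We first solve the equation with a small source in place of initial data.

\begin{prop}[Solution for a small source]\label{prop:fix}
Assume \eqref{A}. Let $G$ be supported in a fixed compact subset of $\mathcal C$, with $\|G\|_{C^{1,p-1}}\le\varepsilon$. If $\varepsilon$ is small, there is $u$ supported in $\mathcal C$ such that
\begin{equation}\label{inteq}
u=E*(F(u)+G),\qquad\|u(\rho)\|_{B^s_r}\lesssim\varepsilon\rho^{-N/2+\kappa}.
\end{equation}
Moreover, $u\in C(\R;H^1)\cap C^1(\R;L^2)$.
\end{prop}

\begin{proof}
The function $F_\sigma(a)=\sigma^{Np/2}F(\sigma^{-N/2}a)$ satisfies \eqref{A} with the same constant as $F$. By \eqref{duh}, we seek a fixed point $v=\rho^{N/2}u$ of
\[
\Phi[v](\rho)=\int_1^\rho\mathcal U(\rho,\sigma)\Bigl(\sigma^{-1-\theta_1}F_\sigma(v(\sigma))+\sigma^{N/2}G(\sigma)\Bigr)d\sigma .
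\]
Let $X$ be the set of $v$ supported in $\mathcal C$ with $\|v(\rho)\|_{B^s_r}\le C_0\varepsilon\rho^\kappa$ for $\rho\ge1$. It is complete for the distance $\sup_\rho\rho^{-\kappa}\|v(\rho)-w(\rho)\|_r$. Splitting the integral at $\sigma=\rho/2$ and using \eqref{choice}, we find
\[
\int_1^\rho(\rho\sigma)^\theta(\rho-\sigma)^{\kappa-\theta}\sigma^{-1-\theta_1+p\kappa}\,d\sigma\lesssim\rho^\kappa .
\]
Also, $\|G(\sigma)\|_{B^s_{r'}}\lesssim\varepsilon$ because $s<p$, and $G(\sigma)=0$ for large $\sigma$. By Proposition \ref{prop:disp} and Lemma \ref{lem:nl},
\[
\|\Phi[v](\rho)\|_{B^s_r}\le C\bigl(\varepsilon+(C_0\varepsilon)^p\bigr)\rho^\kappa\qquad(v\in X),
\]
and $\Phi$ has Lipschitz constant at most $C(C_0\varepsilon)^{p-1}$ on $X$. With $C_0=2C$ and $\varepsilon$ small, $\Phi$ is a contraction of $X$. This proves \eqref{inteq}.

It remains to prove the regularity. On a slab $[0,T]\times\R^N$ the support of $u$ is compact, and $u\in L^{p+1}$ by Lemma \ref{lem:sob}. Since $p+1<q$, we get $F(u)\in L^{q'}$, and then $u\in L^q$ by \eqref{strich}. As $p-1<4/(N-1)$, it follows that $|u|^{p-1}\in L^{(N+1)/2}$. Applying \eqref{pot} to $u(t,x+h)-u(t,x)$ shows that this difference is $O(|h|)$ in $L^q$. Hence $\nabla u\in L^q$ and $\nabla F(u)\in L^{q'}$. Now \eqref{strich} gives $(u,\partial_tu)\in C([0,T];H^{3/2}\times H^{1/2})$.
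\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
After a time translation, the data are given at $t=t_1$ and supported in $|x|\le t_1-3$. Define
\[
U_0=\varepsilon f,\quad U_1=\varepsilon g,\quad U_2=(\Delta-1)U_0+F(U_0),\quad U_3=(\Delta-1)U_1+DF(U_0)U_1 .
\]
Then $U_l$ has norm $O(\varepsilon)$ in $C^{3-l,p-1}(\R^N)$. Whitney's extension theorem \cite[Chapter~VI, Theorem~4]{St} provides $U$ of norm $O(\varepsilon)$ in $C^{3,p-1}(\R^{1+N})$ with $\partial_t^lU(t_1)=U_l$ for $0\le l\le3$. Multiplying by a cut-off, we may assume that $U$ is supported in $\{|t-t_1|\le1,\ |x|\le t_1-2\}\subset\mathcal C$.

The function $(\Box+1)U-F(U)$ vanishes on $t=t_1$ together with its first derivatives. Hence
\[
G=\mathbf 1_{\{t<t_1\}}\bigl((\Box+1)U-F(U)\bigr)
\]
has norm $O(\varepsilon)$ in $C^{1,p-1}$. Let $u$ be given by Proposition \ref{prop:fix}. For $t<t_1$, both $u$ and $U$ solve the integral equation in \eqref{inteq}, so they coincide there by \eqref{pot}. Thus $u$ has the prescribed data at $t_1$, and it solves $\Box u+u=F(u)$ for all $t>t_1$. Since $H^1\subset L^q$, uniqueness follows from \eqref{pot} on backward light cones.
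\end{proof}

\section{Proof of Theorem \ref{thm:blow}}\label{sec:blow}

In this section $1<p\le p_*$. We identify $\C$ with $\R^2$, and $D$ denotes real differentiation. Put
\begin{equation}\label{gamma}
\gamma=N-\frac2{p_*-1}=N+1-\frac{(N+2)p_*}2 .
\end{equation}
Since $N\ge4$, we have $\gamma>0$. The equation defining $p_*$ also gives
\begin{equation}\label{crit}
\gamma+1-\frac N2=-\frac1{p_*}.
\end{equation}

We begin with the test function. Fix $0\le\varphi\in C_0^\infty(B(0,1/10))$ with $\int\varphi=1$, and set
\[
\psi_R(t,x)=\int\exp\Bigl(\frac{ix\cdot\xi}R-it\sqrt{1+R^{-2}(|\xi|^2-2i)}\Bigr)\varphi(\xi)\,d\xi .
\]
Then $(\Box+1-2iR^{-2})\psi_R=0$. The square root equals $1+R^{-2}m_R(\xi)$, where $m_R\to|\xi|^2/2-i$ with all derivatives on the support of $\varphi$ as $R\to\infty$. For large $R$, integration by parts in $\xi$ gives the first of the following bounds, and inspection of the phase gives the second:
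\begin{align}
|\psi_R|+|\partial_t\psi_R|&\lesssim e^{-t/(2R^2)}\jb{x/R}^{-N-1}&&(t\ge0),\label{psi1}\\
\Re(e^{it}\psi_R)&\ge1/2&&(0\le t\le R^{3/2},\ |x|\le6R).\label{psi2}
\end{align}

\begin{lem}[Upper bound for the source]\label{lem:upper}
Let $R$ be large, $A>0$, $t_0\ge0$, and $S\in C_0^\infty((t_0,R^2)\times\R^N)$. Let $z$ be complex-valued and $y$ real-valued, both in the class of Definition \ref{def:sol} on $[t_0,R^3]$. Suppose that $z$ has zero data at $t_0$ and that
\[
\bigl|(\Box+1-2iR^{-2})z-S\bigr|\le4AR^{-2},\qquad(\Box+1)y=|y|^p+|z|^p .
\]
Then, with $C$ depending only on $N$ and $p$,
\[
\Bigl|\iint S\psi_R\,dx\,dt\Bigr|\le CR^N\bigl(A+e^{-R/4}\bigr).
\]
\end{lem}

\begin{proof}
Let $Q$ be a unit cube in the slab $\Sigma=[R^3-2,R^3-1]\times\R^N$. Let $0\le\eta\le1$ be a translate of a fixed cut-off, equal to $1$ on $Q$ and supported in the doubled cube. Since $|(\Box+1)\eta^{2p'}|\lesssim\eta^{2p'/p}$, the equation for $y$ gives
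\[
\iint(|y|^p+|z|^p)\eta^{2p'}\lesssim\Bigl(\iint|y|^p\eta^{2p'}\Bigr)^{1/p}.
\]
By Young's inequality, $\iint_Q|z|^p\lesssim1$, and so $\iint_Q|z|\lesssim1$.

Now test the equation for $z$ against $\chi(t)\psi_R$, where $\chi=1$ for $t\le R^3-2$ and $\chi=0$ for $t\ge R^3-1$. We obtain
\[
\Bigl|\iint S\psi_R\Bigr|\le4AR^{-2}\iint_{t\ge0}|\psi_R|+C\iint_\Sigma|z|\bigl(|\psi_R|+|\partial_t\psi_R|\bigr).
\]
The claim follows from \eqref{psi1}, after summing over unit cubes in the last term.
\end{proof}

We shall apply this with $A\sim R^{-2/(p_*-1)}$, so that the bound is $O(R^\gamma)$. To violate it, we must write suitable sources as functions of other components of the solution.

\begin{defi}[Clock]
Let $\Omega=\T\times(\tau_0,\infty)\times B$, where $B\subset B(0,2)\subset\R^N$ is an open ball. A smooth map $\mathcal V:\Omega\to\C\times\C^N$ is a \emph{clock with constant $M$} if
\[
\mathcal V(\vartheta,\tau,\zeta)=e^{i\vartheta-N\tau/2}\bigl((1,\zeta)+\mathcal E(\vartheta,\tau,\zeta)\bigr),\qquad\|\mathcal E\|_{C^1}\le\eta_0,\quad\|\mathcal E\|_{C^2}\le M .
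\]
Here $\eta_0=\eta_0(N)>0$ is a small constant, fixed in the next proof.
\end{defi}

\begin{lem}[Reading a clock]\label{lem:read}
Let $\mathcal V$ be a clock with constant $M$, and let $h\in C_0^\infty(\Omega)$ be supported in $|\tau-\log T|\le1$. There is $K\in C_0^\infty(\C^{1+N})$, supported where $|V_0|\sim|V|\sim T^{-N/2}$, such that
\[
K\circ\mathcal V=h,\qquad\|D^lK\|_\infty\le C_MT^{lN/2}\|h\|_{C^l}\quad(l=0,1,2).
\]
\end{lem}

\begin{proof}
For $V=(V_0,V')$ with $V_0\ne0$, put
\[
\Pi(V)=\Bigl(\arg V_0,\ -\frac2N\log|V_0|,\ \Re\frac{V'}{V_0}\Bigr).
\]
The map $\Psi=\Pi\circ\mathcal V$ lifts to the convex set $\R\times(\tau_0,\infty)\times B$. There it differs from the identity by a function that is periodic in $\vartheta$, is $O(\eta_0)$ in $C^1$, and is bounded by $C_M$ in $C^2$. For small $\eta_0$, it follows that $\Psi$ is a diffeomorphism of $\Omega$ onto an open set, and the first two derivatives of $\Psi^{-1}$ are bounded by $C_M$.

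Extend $h\circ\Psi^{-1}$ by zero, and set
\[
K(V)=\chi(V'/V_0)\,(h\circ\Psi^{-1})(\Pi(V)),
\]
where $\chi\in C_0^\infty(\C^N)$ equals $1$ on the ball of radius $3$. On the support of $K$ we have $|V_0|\sim|V|\sim T^{-N/2}$, and $|D^l\Pi|\lesssim T^{lN/2}$ for $l=1,2$. The chain rule finishes the proof.
\end{proof}

The first clock is a free wave. We append some of its derivatives, so that the nonlinearity can recognize the region in which the asymptotic expansion is valid. We write $\|S\|_{(l)}$ for the $C^l$ norm of $S$ in the variables $(\log t,x/t)$.

\begin{lem}[The first clock]\label{lem:first}
There are $t_0\ge1$, $c_1>0$ and a solution $Y:[t_0,\infty)\times\R^N\to\C^{2N+2}$ of $(\Box+1)Y=0$, with data in $C_0^\infty$, that have the following property. Let $S\in C_0^\infty(\{t>t_0,\ |x|<c_1t\})$ be supported in $|\log(t/T)|\le1$. Then there is $H[S]\in C_0^\infty(\C^{2N+2})$ such that:
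\begin{itemize}
\item[(i)] $H[S](Y(t,x))=S(t,x)$ for all $t>t_0$ and $x\in\R^N$;
\item[(ii)] $H[S](a)$ vanishes unless $|a|\sim T^{-N/2}$, and $\|D^lH[S]\|_\infty\lesssim T^{lN/2}\|S\|_{(l)}$ for $l\le2$;
\item[(iii)] if $\alpha>0$, $t>t_0$ and $H[S](\alpha Y(t,x))\ne0$, then $\alpha t^{-N/2}\sim T^{-N/2}$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $S_0\in C_0^\infty(\R^{1+N})$, radial in $x$, with $c_+\widehat S_0(1,0)=1$ and $\widehat S_0(-1,0)=0$. Put
\[
W=E*S_0,\qquad L=t\nabla+x\partial_t,\qquad Y=(W,\ i\nabla W,\ \partial_tW,\ LW).
\]
The operators $\nabla$, $\partial_t$ and $L$ commute with $\Box+1$. So $Y$ is a free wave for large $t$, and Proposition \ref{prop:asym} applies to each component.

Because $S_0$ is radial, the limiting amplitudes of $(W,i\nabla W,\partial_tW)$ are $(1,\nu,i)+O(|\nu|^2)$ for the sign $+$, and $O(|\nu|^2)$ for the sign $-$. Replace $e^{\pm i\rho}$ by $e^{\pm i\vartheta}$ in the expansion, take $c_0$ small, and then take $t_0$ large. On $\Gamma=\{t>t_0,\ |x|<c_0t\}$ we obtain
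\[
(W,i\nabla W)=\mathcal V(\rho,\log t,x/t),\qquad|\partial_tW-iW|\le\tfrac14|W|,\qquad|LW|\le C_1|W|,
\]
where $\mathcal V$ is a clock with $B=B(0,c_0)$. Let $c_1=c_0/20$. After increasing $t_0$, we also have $t_0>8C_1/c_0$, and $|\nabla W|\le c_0|W|/8$ for $t>t_0$, $|x|\le c_1t$.

Write points of $\C^{2N+2}$ as $a=(a_0,a_1,a_2,a_3)$, according to the four blocks of $Y$. Consider the open cone
\[
\mathcal O=\bigl\{|a_1|<c_0|a_0|/4,\quad|a_2-ia_0|<|a_0|/2,\quad|a_3|<2C_1|a_0|\bigr\}.
\]
If $t>t_0$ and $Y(t,x)\in\mathcal O$, the identity $x\partial_tW=LW-t\nabla W$ gives $|x|\le4C_1+c_0t/2<c_0t$. Thus
\begin{equation}\label{cert}
Y(t,x)\in\mathcal O\quad\Longrightarrow\quad(t,x)\in\Gamma .
\end{equation}

Let $\chi$ be smooth away from $0$, homogeneous of degree zero and supported in $\mathcal O$, with $\chi(Y(t,x))=1$ for $t>t_0$, $|x|\le c_1t$. Let $K$ be given by Lemma \ref{lem:read} for $h(\vartheta,\tau,\zeta)=S(e^\tau,e^\tau\zeta)$, and set $H[S](a)=\chi(a)K(a_0,a_1)$. Then (ii) is immediate, and (i) holds on $\Gamma$. Outside $\Gamma$, both sides of (i) vanish by \eqref{cert}. Finally, (iii) follows from \eqref{cert}, since $\mathcal O$ is a cone and $|W|\sim t^{-N/2}$ on $\Gamma$.
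\end{proof}

We use the first clock to emit a second wave, which is itself a clock at many small velocities. Let $e_1=(1,0,\dots,0)\in\R^N$. Fix $P_0\in C_0^\infty(\{1/2<t<2,\ |x|<c_1t\})$, radial in $x$, with $c_+\iint P_0=1$. The $\C^{1+N}$-valued function $P=(1,i\nabla)(e^{-ix_1}P_0)$ satisfies
\begin{equation}\label{Phat}
c_+\widehat P(0,\zeta)=(1,\zeta)\bigl(1+O(|\zeta-e_1|^2)\bigr).
\end{equation}
For $\lambda>2t_0$ and integers $j,J\ge1$, put $\lambda_j=\lambda^j$ and
\[
P_j(t,x)=\lambda_j^{\gamma-N-1}e^{it}P\Bigl(\frac t{\lambda_j},\frac x{\lambda_j}\Bigr),\qquad V^J=E*\sum_{j=1}^JP_j .
\]

\begin{lem}[The second clock]\label{lem:second}
There are $c_2\in(0,1/2)$ and $M$ such that the following holds for all sufficiently large $\lambda$. For every $J$ there is $t_J$ such that, for $1\le j\le J$,
\[
\lambda_j^{-\gamma}V^J=\mathcal V_{J,j}(\rho,\log t,\lambda_jx/t)\qquad\text{for }t>t_J,\quad|\lambda_jx/t-e_1|<c_2,
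\]
where $\mathcal V_{J,j}$ is a clock with constant $M$ on $\T\times(\log t_J,\infty)\times B(e_1,c_2)$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:asym}, the limiting amplitudes of $\lambda_j^{-\gamma}V^J$ are
\[
c_\pm\jb\xi^{N/2}\sum_{l=1}^J\Bigl(\frac{\lambda_l}{\lambda_j}\Bigr)^\gamma\widehat P\bigl(\lambda_l(\pm\jb\xi-1),\lambda_l\xi\bigr).
\]
We regard them as functions of $\zeta=\lambda_j\nu\in B(e_1,1/2)$, and measure all errors in $C^2$. In this sense,
\[
\lambda_j\xi=\zeta+O(\lambda^{-1}),\qquad\lambda_j(\jb\xi-1)=O(\lambda^{-1}).
\]

Consider the sign $+$. The term $l=j$ equals $c_+\widehat P(0,\zeta)+O(\lambda^{-1})$. A term with $l<j$ is $O(\lambda^{-\gamma(j-l)})$. A term with $l>j$ is $O(\lambda^{-(l-j)})$, because $|\lambda_l\xi|\sim\lambda^{l-j}$ and $\widehat P$ is a Schwartz function. For the sign $-$, the first argument of $\widehat P$ has modulus at least $2\lambda_l$, so the $l$-th term is $O(\lambda^{-l})$.

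Since $\gamma>0$, these errors add up to $O(\lambda^{-\gamma}+\lambda^{-1})$, uniformly in $j$ and $J$. Replace $e^{\pm i\rho}$ by $e^{\pm i\vartheta}$ as before. In view of \eqref{Phat}, it suffices to take $c_2$ small, then $\lambda$ large, and finally $t_J$ large.
\end{proof}

We fix $\lambda>2/c_1$ as in Lemma \ref{lem:second}. We also take it so large that the supports in Lemma \ref{lem:first}(ii) are disjoint whenever the two values of $T$ differ by a factor of at least $\lambda$.

The nonlinearity will be a sum of pieces of the following kind. Call a smooth function $H$ vanishing near the origin an \emph{atom at scale} $\delta\in(0,1]$ if
\[
\|DH\|_\infty\le C\delta^{p_*-1},\qquad\|D^2H\|_\infty\le C\delta^{p_*-2},
\]
with $C$ depending only on $N$. An atom satisfies
\begin{equation}\label{atom}
|DH(a)-DH(b)|\le2C\min\bigl(1,|a-b|^{p_*-1}\bigr)\le2C|a-b|^{p-1}.
\end{equation}
For a finite sum of atoms with disjoint supports, at most two terms contribute to the left-hand side, so \eqref{atom} holds with $4C$ in place of $2C$. By the Arzel\`a--Ascoli theorem, the same is true for a countable sum. Such a sum is therefore globally Lipschitz and satisfies \eqref{A}.

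\begin{lem}[Lower bound for the source]\label{lem:lower}
Let $0<\varepsilon\le1$ and $J\ge1$, and let $R$ be sufficiently large in terms of $\varepsilon$ and $J$. There are atoms
\[
H_j:\C^{2N+2}\to\C^{1+N},\qquad Q_j:\C^{2N+2}\times\C^{1+N}\to\C\qquad(1\le j\le J),
\]
each family having disjoint supports, such that $H_j(\varepsilon Y)=\varepsilon^{p_*}P_j$ for $t>t_0$. Moreover, the function
\[
S=\sum_{j=1}^JQ_j(\varepsilon Y,\varepsilon^{p_*}V^J)
\]
belongs to $C_0^\infty((t_0,R^2)\times\R^N)$, and with $c=c(N)>0$,
\begin{equation}\label{lower}
\Re\iint S\psi_R\,dx\,dt\ge c\,J\varepsilon^{p_*^2}R^\gamma .
\end{equation}
\end{lem}

\begin{proof}
Define
\begin{equation}\label{Hj}
H_j(a)=\varepsilon^{p_*}H[P_j](a/\varepsilon).
\end{equation}
By \eqref{gamma}, $\|P_j\|_{(l)}\lesssim\lambda_j^{l-(N+2)p_*/2}$. Lemma \ref{lem:first} shows that $H_j$ is an atom at scale $\varepsilon\lambda_j^{-(N+2)/2}$, and that $H_j(\varepsilon Y)=\varepsilon^{p_*}P_j$.

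Next fix a nonzero $0\le\beta\in C_0^\infty((-1,1)\times B(e_1,c_2))$, and put
\[
T_j=R\lambda_j,\qquad\beta_j(t,x)=\beta\bigl(\log(t/T_j),\lambda_jx/t\bigr).
\]
For large $R$, the support of $\beta_j$ lies in $\{\max(t_0,t_J)<t\le R^{3/2},\ |x|\le6R\}$. In the variables $\tau=\log t$ and $\zeta=\lambda_jx/t$, we have
\[
t-\rho=\Theta_j(\tau,\zeta):=e^\tau\Bigl(1-\sqrt{1-\lambda_j^{-2}|\zeta|^2}\Bigr).
\]
On the support of $\beta_j$, the first two derivatives of $\Theta_j$ are $O(T_j\lambda_j^{-2})=O(R/\lambda_j)$. Apply Lemma \ref{lem:read} to the clock $\mathcal V_{J,j}$ and the function
\[
h=e^{i\vartheta+i\Theta_j(\tau,\zeta)}\beta(\tau-\log T_j,\zeta).
\]
For $R\ge\lambda_J$, we obtain $K_j$ with
\[
K_j(\lambda_j^{-\gamma}V^J)=e^{it}\beta_j\ \text{ on }\operatorname{supp}\beta_j,\qquad\|D^lK_j\|_\infty\lesssim\bigl(T_j^{N/2}R/\lambda_j\bigr)^l\quad(l\le2).
\]
The constants are independent of $j$ and $J$. Using \eqref{crit}, set
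\[
\delta_j=\varepsilon^{p_*}\lambda_j^{\gamma+1}R^{-1}T_j^{-N/2}=\varepsilon^{p_*}\lambda_j^{-1/p_*}R^{-(N+2)/2},
\]
and define
\begin{equation}\label{Qj}
Q_j(a,b)=\delta_j^{p_*}\,H[\beta_j](a/\varepsilon)\,K_j\bigl(\varepsilon^{-p_*}\lambda_j^{-\gamma}b\bigr).
\end{equation}
Each derivative in $b$ costs a factor $C\delta_j^{-1}$. Each derivative in $a$ costs $C\varepsilon^{-1}\lambda_jT_j^{N/2}$, which is smaller than $\delta_j^{-1}$ for large $R$. So $Q_j$ is an atom at scale $\delta_j$. The supports within each family are disjoint by the choice of $\lambda$.

By Lemma \ref{lem:first}(i) and \eqref{gamma}, at every point with $t>t_0$,
\[
Q_j(\varepsilon Y,\varepsilon^{p_*}V^J)=\delta_j^{p_*}e^{it}\beta_j^2=\varepsilon^{p_*^2}\lambda_j^{-1}R^{\gamma-N-1}e^{it}\beta_j^2 .
\]
Since $dx\,dt=t^{N+1}\lambda_j^{-N}d\zeta\,d\tau$, we have $\iint\beta_j^2\sim\lambda_jR^{N+1}$. By \eqref{psi2}, each $j$ contributes at least $c\,\varepsilon^{p_*^2}R^\gamma$ to \eqref{lower}.
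\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blow}]
We first build the terms that lead to the equation for $z$ in Lemma \ref{lem:upper}. Different values of $k$ will use different complex lines in $\C^2$. Let $\mathbf e_k=(\cos2^{-k},\sin2^{-k})$ for $k\ge1$. Choose smooth functions $\chi_k$ on $\C^2\setminus\{0\}$, homogeneous of degree zero and with disjoint supports, such that $\chi_k=1$ on $\C\mathbf e_k\setminus\{0\}$. Let $0\le\chi_0\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\[
G_k(z)=2iR_k^{-2}\chi_0(|z|/A_k)\chi_k(z)\,z .
\]
Then $\|DG_k\|_\infty\le C_kR_k^{-2}$ and $\|D^2G_k\|_\infty\le C_kR_k^{-2}A_k^{-1}$, where $C_k$ does not depend on $R_k$ or $A_k$. With
\[
A_k=(C_kR_k^{-2})^{1/(p_*-1)}
\]
and $R_k$ large, $G_k$ is an atom at scale $A_k$. For $(R,A)=(R_k,A_k)$, the bound in Lemma \ref{lem:upper} is at most $M_kR_k^\gamma$, where $M_k$ depends only on $k$, $N$ and $p$.

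We choose the parameters inductively, starting from $\varepsilon_1=1$. Given $\varepsilon_k$, take $J_k$ with
\begin{equation}\label{Jk}
c\,J_k\varepsilon_k^{p_*^2}>M_k .
\end{equation}
Then take $R_k\ge\lambda^{J_k}$ so large that Lemmas \ref{lem:upper} and \ref{lem:lower} apply and $A_k\le1$. Let $H_{k,j}$ and $Q_{k,j}$ be the atoms \eqref{Hj} and \eqref{Qj} for $(\varepsilon_k,J_k,R_k)$. Finally, put
\begin{equation}\label{eps}
\varepsilon_{k+1}=\varepsilon_kR_k^{-2N}.
\end{equation}

Consider the following system for $u=(a,b,z,y)\in\C^{2N+2}\times\C^{1+N}\times\C^2\times\R\cong\R^{6N+11}$:
\begin{equation}\label{system}
\begin{aligned}
(\Box+1)a&=0,\\
(\Box+1)b&=\sum_k\sum_{j\le J_k}H_{k,j}(a),\\
(\Box+1)z&=\sum_kG_k(z)+\sum_k\sum_{j\le J_k}Q_{k,j}(a,b)\,\mathbf e_k,\\
(\Box+1)y&=|y|^p+|z|^p .
\end{aligned}
\end{equation}
Each $H_{k,j}$ and $Q_{k,j}$ contains a factor $H[\,\cdot\,](a/\varepsilon_k)$ with $1\le T\le R_k^2$. It is thus supported where $\varepsilon_kR_k^{-N}\lesssim|a|\lesssim\varepsilon_k$. By \eqref{eps}, and since the $R_k$ are large, these ranges are disjoint for different $k$. So each of the three sums in \eqref{system} is a sum of atoms with disjoint supports, and the right-hand side satisfies \eqref{A}.

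As the system is autonomous, we may prescribe the data at $t=t_0$. Let
\[
f=(Y(t_0),0,0,0),\qquad g=(\partial_tY(t_0),0,0,0).
\]
Suppose that the solution with data $\varepsilon_k(f,g)$ exists on $[t_0,R_k^3]$. Then $a=\varepsilon_kY$.

Only the atoms with index $k$ act on $a$ during this time. Indeed, suppose that $H_{l,j}(a)$ or $Q_{l,j}(a,b)$ is nonzero at some time $t\in(t_0,R_k^3]$. By Lemma \ref{lem:first}(iii),
\[
\varepsilon_kt^{-N/2}\sim\varepsilon_lT^{-N/2}\qquad\text{for some }T\in[1,R_l^2].
\]
Hence $\varepsilon_kR_k^{-3N/2}\lesssim\varepsilon_l$ and $\varepsilon_lR_l^{-N}\lesssim\varepsilon_k$. By \eqref{eps}, this forces $l=k$.

Lemma \ref{lem:lower} now shows that $b=\varepsilon_k^{p_*}V^{J_k}$ and
\[
(\Box+1)z=\sum_lG_l(z)+S\,\mathbf e_k,
\]
where $S$ satisfies \eqref{lower}. The function $\sum_lG_l$ is globally Lipschitz. On the line $\C\mathbf e_k$ it equals $G_k$, which maps this line into itself. By uniqueness, $z=\tilde z\,\mathbf e_k$, where $\tilde z$ has zero data and
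\[
(\Box+1-2iR_k^{-2})\tilde z-S=2iR_k^{-2}\bigl(\chi_0(|\tilde z|/A_k)-1\bigr)\tilde z .
\]
The right-hand side is at most $4A_kR_k^{-2}$ in modulus. Lemma \ref{lem:upper} and \eqref{lower} therefore give
\[
c\,J_k\varepsilon_k^{p_*^2}R_k^\gamma\le\Bigl|\iint S\psi_{R_k}\,dx\,dt\Bigr|\le M_kR_k^\gamma,
\]
which contradicts \eqref{Jk}. This proves the theorem for $d=6N+11$. For larger $d$, we add components with zero nonlinearity and zero data.
\end{proof}

\appendix
\section{Proof of the dispersive estimate between hyperboloids}\label{app}

\begin{proof}[Proof of Proposition \ref{prop:disp}]
We embed $\mathcal U$ in an analytic family by fractional integration in $(\rho-\sigma)^2$, keeping $\rho\sigma$ fixed.

We start with the $L^2$ bounds. For any solution of the differential equation in \eqref{ode}, the quantity $|\partial_\rho\phi|^2+(1+b\rho^{-2})|\phi|^2$ is nonincreasing in $\rho$. Apply this to $\phi$, and to $-\partial_\sigma\phi$, which has data $(1,0)$ at $\rho=\sigma$. For $\rho\ge\sigma$ we get
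\[
|\phi|\le1,\qquad|\partial_\rho\phi|\le1,\qquad|\partial_\sigma\phi|\le\rho/\sigma .
\]
Fix $\ell=\rho\sigma$, and regard $\mathcal U(\rho,\sigma)=\mathcal K(y)$ as a function of $y=(\rho-\sigma)^2\ge0$. The vector field $\rho\partial_\rho-\sigma\partial_\sigma$ annihilates $\ell$ and sends $y$ to $2(\rho^2-\sigma^2)$. By the spectral theorem,
\begin{equation}\label{L2}
\mathcal K(0)=0,\qquad\|\mathcal K(y)\|_{2\to2}\le1,\qquad\|\mathcal K'(y)\|_{2\to2}\le\frac\rho{\rho^2-\sigma^2}\le y^{-1/2}.
\end{equation}
For $\Re\alpha>-1$, define the analytic family
\[
\mathcal K_\alpha(y)=\frac1{\Gamma(\alpha+1)}\int_0^y(y-y_1)^\alpha\mathcal K'(y_1)\,dy_1 .
\]
Then $\mathcal K_0=\mathcal K$. For $0<\epsilon<1/2$ and $-1+\epsilon\le\Re\alpha\le N/2$, \eqref{L2} gives
\begin{equation}\label{left}
\|\mathcal K_\alpha(y)\|_{2\to2}\le C_\epsilon e^{C|\Im\alpha|}\,y^{\Re\alpha+1/2}.
\end{equation}

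Next we identify the kernel. Let $\chi_+^a=y_+^a/\Gamma(a+1)$, continued analytically in $a$ as a distribution, and put
\[
\mathcal J_a=\sum_{l\ge0}\frac{(-1/4)^l}{l!}\chi_+^{a+l}.
\]
Then $\chi_+^{\alpha-1}*\mathcal J_a=\mathcal J_{a+\alpha}$, and $\mathcal J_a(y)=2^ay^{a/2}J_a(\sqrt y)$ for $y>0$, where $J_a$ is the Bessel function. Outside the closed backward light cone, we have the classical formula $E=c_N\mathcal J_{(1-N)/2}(t^2-|x|^2)$.

If $\omega,\omega'\in\HH^N$ are at distance $D$, the Minkowski square of $\rho(\jb\omega,\omega)-\sigma(\jb{\omega'},\omega')$ is $y-2\ell(\cosh D-1)$. Hence, for $v\in C_0^\infty(\HH^N)$ and $y>0$,
\[
(\mathcal K(y)v)(\omega)=c_N\ell^{N/2}\bigl(\mathcal J_{(1-N)/2}*v_\omega\bigr)(y),
\]
where $v_\omega$ is the push-forward of $v\,d\mu$ under $\omega'\mapsto2\ell(\cosh D-1)$. In polar coordinates about $\omega$, one sees that $v_\omega$ is $y_+^{N/2-1}$ times a smooth function. Since $\chi_+^{(1-N)/2}*\chi_+^{N/2-1}=\chi_+^{1/2}$, the right-hand side is continuous across $y=0$. The identity therefore holds on all of $\R$, with $\mathcal K(y)=0$ for $y<0$.

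Convolving with $\chi_+^{\alpha-1}$, we find that for $\Re\alpha=N/2$ the operator $\mathcal K_\alpha(y)$ has the kernel
\[
c_N\ell^{N/2}\mathcal J_{\alpha+(1-N)/2}\bigl(y-2\ell(\cosh D-1)\bigr).
\]
The index has real part $1/2$. The standard bound $|J_{1/2+ib}(x)|\le Ce^{C|b|}x^{-1/2}$ for $x>0$ gives
\begin{equation}\label{right}
\|\mathcal K_\alpha(y)\|_{1\to\infty}\le Ce^{C|\Im\alpha|}\ell^{N/2}\qquad(\Re\alpha=N/2).
\end{equation}

We apply Stein's interpolation theorem \cite[Chapter~V, Theorem~4.1]{SW} between \eqref{left} on $\Re\alpha=-1+\epsilon$ and \eqref{right}. At $\alpha=0$ it yields
\[
\|\mathcal U(\rho,\sigma)\|_{r'\to r}\le C(\rho\sigma)^\theta(\rho-\sigma)^{-\theta(1-2\epsilon)/(1-\epsilon)},\qquad\frac1r=\frac12-\frac\theta N,
\]
for $\theta=\theta_\epsilon:=N(1-\epsilon)/(N+2-2\epsilon)$. Interpolation with $\|\mathcal U\|_{2\to2}\le1$ extends this to $0<\theta\le\theta_\epsilon$. Since $\theta_\epsilon\to N/(N+2)$ as $\epsilon\to0$, the estimate follows with $\kappa=\theta\epsilon/(1-\epsilon)$. The Besov version holds because $\mathcal U$ commutes with $\Delta_{j,h}$.
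\end{proof}

\end{document}
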